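\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{exa}[theo]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}\,}
\def\P{{\mathbb P}}
\def\eps{\varepsilon}
\def\sA{{\mathcal A}}
\def\sL{{\mathcal L}}
\def\Ad{{\rm Ad}}
\def\supp{{\rm supp}\,}

\title{From central to local limit theorems\\ for random walks on nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Gnedenko's local limit theorem on torsion free finitely generated nilpotent groups. If a random walk, after centering and a linear normalization under which the group law converges, has a full limit in distribution, then it satisfies the local limit theorem, uniformly over the group and in total variation. No symmetry, moment or regularity assumption is made. Without centering, we give a necessary and sufficient condition for such convergence. For the long range walks of Chen, Kumagai, Saloff-Coste, Wang and Zheng, vague convergence of the rescaled step distribution to a generating measure is thus the only hypothesis needed. For non-lattice walks we prove Stone's theorem when the normalization preserves the dimensions of the lower central series, and show that it can fail otherwise. In particular, every full operator-stable law on a simply connected nilpotent Lie group has a bounded continuous density.
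\end{abstract}

\tableofcontents

\section{Setting the stage}\label{S:1}

The subject of this work is the passage from convergence in distribution to local limit theorems for random walks on nilpotent groups. We first recall the abelian situation and look at one non-abelian example.

\subsection{The abelian picture}

Let $S_n$ be an aperiodic random walk on $\Z^d$. Suppose that, for some matrices $A_n$ and vectors $g_n$, the variables $A_n^{-1}(S_n-g_n)$ converge in distribution to a law not carried by an affine hyperplane. Then this law has a continuous density $p$, and
$$
\sup_{x\in\Z^d}\big|\,|\det A_n|\,\P(S_n=x)-p(A_n^{-1}(x-g_n))\big|\to0 .
$$
For $d=1$ this is Gnedenko's theorem \cite[\S50]{GK}. See \cite{Gr} for matrix normalizations and \cite{St} for the non-lattice counterpart, due to Stone. Nothing is assumed about the steps beyond aperiodicity and the convergence itself. The proofs use characteristic functions.

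\subsection{An illustrative example on the Heisenberg group}

Equip $\R^3$ with the product
\begin{equation}\label{heis}
(x,y,z)(x',y',z')=\big(x+x',\,y+y',\,z+z'+\tfrac12(xy'-yx')\big).
\end{equation}

\begin{exa}\label{E:1}
Fix $\alpha\in(0,1)$. Let $\mu$ charge the three points $(0,0,0)$, $(0,\pm1,0)$ equally, and give $(k,0,0)$ a mass proportional to $k^{-1-\alpha}$ for each integer $k\ge1$. This walk lives on the discrete Heisenberg group. It is not symmetric, has no mean, and is diffusive in one direction. Let $A_n={\rm diag}(n^{1/\alpha},n^{1/2},n^{1/\alpha+1/2})$. Theorems \ref{T:LLT} and \ref{T:DA} below give
$$
\sup_\gamma\big|n^{1+2/\alpha}\mu^{(n)}(\gamma)-p(A_n^{-1}\gamma)\big|\to0 .
$$
Here $p$ is the joint density at time $1$ of a stable subordinator, an independent Brownian motion, and their L\'evy area.
\end{exa}

Section \ref{S:2} states the results and reviews earlier work. Section \ref{S:3} studies the normalizations, and Section \ref{S:4} proves the pseudo-Poincar\'e inequality on which the local theorems rest. Sections \ref{S:5}, \ref{S:6} and \ref{S:7} treat lattice walks, functional convergence and non-lattice walks, respectively.

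\subsubsection*{Notation}
Throughout, $G$ is a simply connected nilpotent Lie group of dimension $d\ge1$ and class $s$, identified with its Lie algebra $\R^d$ by the exponential map. Thus $e=0$, $x^{-1}=-x$, conjugation by $g$ is the linear map $\Ad(g)$, and Lebesgue measure is a two-sided Haar measure. The lower central series $G=G^1\supset\dots\supset G^{s+1}=\{e\}$ consists of linear subspaces. We write $|x|$ for the Euclidean norm, $B_r=\{|x|<r\}$, and $\lambda(g)f(x)=f(g^{-1}x)$.

The steps $X_i$ are independent with law $\mu$, the product $S_n=X_1\cdots X_n$ has law $\mu^{(n)}$, and
$$
D_n:=S_nS_n'^{-1},
$$
where $S_n'$ is an independent copy of $S_n$. Constants $c,C$ may change from line to line.

\section{Introduction}\label{S:2}

\subsection{Basic question}

By Malcev's theorem, a torsion free finitely generated nilpotent group $\Gamma$ is a lattice in some $G$. Chen, Kumagai, Saloff-Coste, Wang and Zheng \cite{C2} consider a symmetric measure $\mu$ on $\Gamma$ and dilations
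\begin{equation}\label{dil}
\delta_t(x)=(t^{1/\beta_i}x_i)_1^d,\qquad \beta_i\in(0,2),
\end{equation}
in polynomial coordinates. They require the rescaled group laws to converge to a group $G_\bullet$, and they assume:
\begin{itemize}
\item[(A)] $t\delta_{1/t}(\mu)$ converges vaguely on $\R^d\setminus\{0\}$ to a Radon measure $\mu_\bullet$.
\end{itemize}
They prove a functional limit theorem and a local limit theorem on compact sets \cite[Theorems 5.10 and 6.2]{C2}. These need six further hypotheses: two on regularity, (R1)--(R2), two on exit times, (E1)--(E2), and two on tails, (T$\bullet$)--(T$\Gamma$). The six are verified for a class $\mathcal{SM}(\Gamma)$ of stable-like measures \cite[Theorem 10.1]{C2}.

The question is whether, as on $\Z^d$, convergence in distribution is enough on its own. Two related problems are recorded as unsolved in \cite[Section 1.2]{C2}: to describe domains of attraction, and to decide whether full operator-stable laws on nilpotent groups have densities.

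\subsection{Basic ingredients and results}

Given invertible linear maps $A_n$ of $\R^d$, set
$$
V_n=|\det A_n|,\quad [x,y]_n=A_n^{-1}[A_nx,A_ny],\quad x\cdot_ny=A_n^{-1}(A_nx\cdot A_ny).
$$
We call $(A_n)$ a \emph{normalizing sequence} if $[\cdot,\cdot]_n$ converges to a bracket $[\cdot,\cdot]_\bullet$. By the Campbell--Hausdorff formula, the polynomials $\cdot_n$ then converge to the law of a nilpotent group $G_\bullet=(\R^d,\bullet)$. This includes automorphisms of $G$ and, by Subsection \ref{S:coord}, the dilations of \cite{C2}.

A probability measure on $G_\bullet$ is \emph{full} if its projection to the vector space $G_\bullet/G_\bullet^2$ is not carried by an affine hyperplane. Equivalently, it is not carried by a coset of a proper closed connected subgroup. Our standing hypothesis is:
\begin{itemize}
\item[(CL)] For a normalizing sequence $(A_n)$ and some $g_n\in G$, the variables $A_n^{-1}(S_ng_n^{-1})$ converge in distribution to a full measure $\eta$ on $G_\bullet$.
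\end{itemize}
Let $\Gamma_\mu$ be the subgroup generated by the supports of all the $D_m$, and fix $x_0\in\supp\mu$. Then $S_n\in\Gamma_\mu x_0^n$. If $\mu$ is carried by a lattice $\Gamma$, then $\Gamma_\mu\subset\Gamma$ is discrete, and we call $\mu$ \emph{aperiodic on $\Gamma$} when $\Gamma_\mu=\Gamma$. The covolume of a lattice $\Gamma$ is written $c(\Gamma)$.

\begin{theo}[Local limit theorem]\label{T:LLT}
Assume {\rm (CL)} and that $\Gamma_\mu$ is discrete. Then $\Gamma_\mu$ is a lattice, $\eta$ has a density $p\in C_0(\R^d)$ with $|p(z\bullet x)-p(x)|\le C|z|^a$ for some $a>0$, and
\begin{equation}\label{LLT}
\lim_{n\to\infty}\ \sup_{\gamma\in\Gamma_\mu x_0^n}\Big|\frac{V_n}{c(\Gamma_\mu)}\,\mu^{(n)}(\gamma)-p\big(A_n^{-1}(\gamma g_n^{-1})\big)\Big|=0 .
\end{equation}
Moreover, if $\Omega$ is a bounded Borel set with $G=\bigsqcup_{\gamma\in\Gamma_\mu}\Omega\gamma$, then
\begin{equation}\label{TV}
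\lim_{n\to\infty}\sum_{\gamma\in\Gamma_\mu x_0^n}\big|\mu^{(n)}(\gamma)-\eta\big(A_n^{-1}(\Omega\gamma g_n^{-1})\big)\big|=0 .
\end{equation}
\end{theo}

The hypothesis cannot be weakened. If $A_n^{-1}\to0$ and \eqref{LLT} holds for a continuous probability density $p$, then (CL) follows by taking Riemann sums. Theorem \ref{T:poly} extends Theorem \ref{T:LLT} to groups of polynomial growth.

When $g_n=e$, hypothesis (CL) reduces to a classical condition in $\R^d$.

\begin{theo}[Domains of attraction]\label{T:DA}
Let $\mu$ be any probability measure on $G$, and let $(A_n)$ be a normalizing sequence. The following are equivalent.
\begin{enumerate}
\item[\rm(a)] $A_n^{-1}S_n$ converges in distribution to a full measure on $G_\bullet$.
\item[\rm(b)] The vector sums $A_n^{-1}(X_1+\dots+X_n)$ converge in distribution to a measure that is full on $G_\bullet$.
\item[\rm(c)] $(A_n^{-1}S_{[nt]})_{t\ge0}$ converges weakly in the Skorohod $\mathcal J_1$-topology to a L\'evy process $Z$ on $G_\bullet$ for which $Z_1$ is full.
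\end{enumerate}
The process $Z$ has the same L\'evy triplet as the limit in {\rm(b)}.
\end{theo}

\begin{cor}\label{C:A}
Let $\mu$ be a symmetric probability measure on a lattice $\Gamma$. Let $(\delta_t)$ be as in \eqref{dil}, in polynomial coordinates in which the rescaled group laws converge. Then {\rm (A)} alone implies that $(\delta_{1/n}S_{[nt]})_{t\ge0}$ converges weakly to the symmetric pure jump L\'evy process on $G_\bullet$ with L\'evy measure $\mu_\bullet$. If $\mu$ is aperiodic on $\Gamma$, the following are equivalent.
\begin{enumerate}
\item[\rm(i)] {\rm (A)} holds, and $\mu_\bullet$ is not carried by a proper closed connected subgroup of $G_\bullet$.
\item[\rm(ii)] $\delta_{1/n}S_n$ converges in distribution to a full measure.
\item[\rm(iii)] For some continuous probability density $p$,
$$
\sup_{\gamma\in\Gamma}\big|c(\Gamma)^{-1}\det(\delta_n)\,\mu^{(n)}(\gamma)-p(\delta_{1/n}\gamma)\big|\to0 .
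$$
\end{enumerate}
\end{cor}

The hypotheses of \cite[Theorem 6.2]{C2} imply aperiodicity and (i); see \cite[Remark 5.11]{C2}. The six auxiliary hypotheses can therefore be dropped from the convergence statements of \cite{C2}.

Call $\mu$ \emph{non-lattice} if its projection to $G/G^2$ is not carried by a coset of a proper closed subgroup. For such measures we use one more hypothesis:
\begin{itemize}
\item[(C)] $\dim G_\bullet^j=\dim G^j$ for all $j$.
\end{itemize}
It holds automatically when the $A_n$ are automorphisms.

\begin{theo}[Non-lattice local limit theorem]\label{T:NL}
Let $\mu$ be non-lattice. Assume {\rm (CL)} with $g_n=e$, and {\rm (C)}. Then $\eta$ has a density $p\in C_0(\R^d)$ and, for every $\phi\in C_c(G)$,
$$
\lim_{n\to\infty}\ \sup_{g,h\in G}\Big|V_n\,\E\phi(gS_nh)-\int\phi(gxh)\,p(A_n^{-1}x)\,dx\Big|=0 .
$$
\end{theo}

\begin{theo}\label{T:dens}
Let $\eta$ be a full probability measure on $G$. Suppose that for each $n$ there are an automorphism $\tau_n$ and $g_n\in G$ such that $\eta^{(n)}$ is the right translate of $\tau_n(\eta)$ by $g_n$. Then $\eta$ has a density in $C_0(G)$.
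\end{theo}

Without (C), Stone's theorem is false.

\begin{theo}\label{T:cex}
On the Heisenberg group there is a symmetric non-lattice measure that satisfies {\rm (CL)} with $g_n=e$ and a bounded continuous limit density, but for which $\limsup_n V_n\,\P(S_n\in K)=\infty$ for some compact set $K$.
\end{theo}

\subsection{A special case: finite second moment}

B\'enard and Breuillard \cite[Theorem 1.1]{BB1} prove the following central limit theorem. Let $\mu$ be full on $G$, with a finite second moment for the weight filtration attached to its mean in $G/G^2$. Then (CL) holds with a smooth limit, where $A_n$ is the dilation by $\sqrt n$ associated with that filtration. In the centered case $g_n=e$, and $G_\bullet$ is the graded group of the lower central series, so (C) holds.

Theorem \ref{T:LLT} thus gives the local limit theorem for all such measures on lattices, centered or not. Theorem \ref{T:NL} gives it for all centered non-lattice ones. In both cases the moment condition is that of the central limit theorem.

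\begin{rem}
We do not treat the cases between discrete and non-lattice, nor non-lattice walks that require centering. We obtain no rates of convergence.
\end{rem}

\subsection{Prior results}

\subsubsection*{Functional type limit theorems}
Limits on a group different from the original one go back to Cr\'epel and Raugi \cite{CR}. That the limit group may depend on a heavy tailed measure is the point of \cite{C2}, from which we take the idea of a normalizing sequence. For normalization by automorphisms, results in the direction of Theorem \ref{T:DA} are in \cite{No} and \cite[Chapter 2]{HS}, and we claim no novelty in that case. The uniqueness step in our proof is the convergence of types argument used there. G\l owacki \cite{Gl} studied the regularity of symmetric stable densities when they exist.

\subsubsection*{Local limit theorems}
Alexopoulos \cite{Al} treated finitely supported centered walks on discrete groups of polynomial growth. For non-lattice walks, see \cite{Br,Ho}, and \cite{DH}, which also allows centered lattice walks on the Heisenberg group. The most general non-lattice result we know is \cite[Theorem 1.1]{BB2}. It allows a drift, but needs a moment of order larger than the homogeneous dimension plus two. The remark following it lists two open problems: the lattice case, and uniformity over all $g,h$. Theorem \ref{T:LLT} settles the first when $\Gamma_\mu$ is discrete, and Theorem \ref{T:NL} settles the second for centered walks. For heavy tailed walks, we know of no local limit theorem on non-abelian nilpotent groups beyond \cite{C2}.

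Deriving upper bounds from pseudo-Poincar\'e inequalities is classical \cite{VSC}. Such inequalities were proved for various families of stable-like measures in \cite{SZ,C1,SZg}. The length $g\mapsto\|\lambda(g)\mu^{(n)}-\mu^{(n)}\|_2$ also appears in Tao's inverse theorem \cite{Ta}. Combining equicontinuity with weak convergence is the scheme of \cite{CH}, used in \cite{C2}. The new point is that the pseudo-Poincar\'e inequality can be extracted from convergence in distribution, by induction on scales.

\section{Normalizing sequences and the limit group}\label{S:3}

\subsection{Comparison of scales}

Assume (CL). Then $A_m^{-1}D_m$ converges in distribution to $Y\bullet Y'^{-1}$, where $Y,Y'$ are independent with law $\eta$. By fullness, the support of this limit spans $G_\bullet/G_\bullet^2$. So it contains points $x_1,\dots,x_r$ that generate the Lie algebra of $G_\bullet$. We fix these points. For every $\rho>0$ there is $c_\rho>0$ such that, for all large $m$,
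\begin{equation}\label{gen}
\P\big(|A_m^{-1}D_m-x_i|<\rho\big)\ge c_\rho,\qquad 1\le i\le r .
\end{equation}

\begin{lem}\label{L:triv}
Let $T:H\to H'$ be a continuous homomorphism of simply connected nilpotent Lie groups. Let $W_k,W_k'$ be independent random walks on $H$ driven by the same full measure. If the family $T(W_kW_k'^{-1})$, $k\ge1$, is tight, then $T$ is trivial.
\end{lem}
\begin{proof}
Otherwise there is a non-zero homomorphism $\chi:T(H)\to\R$. By fullness, $\chi T(W_kW_k'^{-1})$ is a non-degenerate symmetric random walk on $\R$. Such a walk is not tight.
\end{proof}

\begin{pro}\label{P:scale}
Under {\rm (CL)}, there is $L\ge2$ such that
\begin{equation}\label{doub}
\|A_n^{-1}A_m\|\le L\quad\mbox{for all }m\le2n,\qquad\mbox{and}\qquad A_n^{-1}\to0 .
\end{equation}
If $g_n=e$, then in addition $A_n^{-1}A_m\to0$ as $m/n\to0$.
\end{pro}

\begin{proof}
\emph{Step 1: the family $\{A_n^{-1}D_m: m\le2n\}$ is tight.} Say that a family of variables $U$ indexed by $n$, and possibly other parameters, is tight at scale $n$ if the $A_n^{-1}U$ are tight. This property is preserved by bounded linear combinations and by products of boundedly many factors.

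Let $i+k\le n$. Let $W,Y,Y',U$ be independent, with laws $\mu^{(i)}$, $\mu^{(k)}$, $\mu^{(k)}$, $\mu^{(n-i-k)}$. Both $WYU$ and $WY'U$ have law $\mu^{(n)}$. Hence
\begin{equation}\label{conj}
\Ad(W)(YY'^{-1})=(WYUg_n^{-1})(WY'Ug_n^{-1})^{-1}
\end{equation}
is tight at scale $n$, uniformly in $i,k$.

Now let $n\ge s$ and $m\le2n$. Cut $S_m=Y_1\cdots Y_q$ into $q\le4s$ blocks of at most $n/s$ steps, and cut $S_m'$ in the same way. Replacing one block at a time gives
$$
D_m=\Delta_q\cdots\Delta_1,\qquad \Delta_i=\Ad(Y_1\cdots Y_{i-1})(Y_iY_i'^{-1}).
$$
Write $\Ad(Y_j)=I+N_j$. Any product of $s$ of the maps $N_j$ vanishes. So $\Ad(Y_1\cdots Y_{i-1})$ is a bounded integer combination of maps $\Ad(W)$, where $W$ is an ordered product of at most $s-1$ of the blocks $Y_1,\dots,Y_{i-1}$. Thus $\Delta_i$ is a bounded combination of variables of the form \eqref{conj}, and Step 1 follows.

\emph{Step 2: the bound $L$.} Choose $d$ bracket monomials in $x_1,\dots,x_r$ that form a basis of $\R^d$. Take $\rho$ small and $m\ge m_0$, with $m_0$ large. The same monomials, computed with $[\cdot,\cdot]_m$ at any points $x_i'$ with $|x_i'-x_i|<\rho$, then form a basis whose dual basis is bounded. By \eqref{gen} and Step 1, for $m_0\le m\le2n$ we can choose the $x_i'$ so that $|A_n^{-1}A_mx_i'|\le C$. The map $A_n^{-1}A_m$ carries $[\cdot,\cdot]_m$ to $[\cdot,\cdot]_n$. It is therefore bounded on this basis, and so bounded in norm. For $m<m_0$, factor through $A_{m_0}$.

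The same argument shows that $\supp D_{m_0}$ generates the Lie algebra of $G$. In particular, $\mu$ is full on $G$.

\emph{Step 3: the limits.} By Step 2, $A_n^{-1}$ is bounded. Any limit point $T$ is a homomorphism $G\to G_\bullet$. By Step 1 the family $(TD_k)_{k\ge1}$ is tight, so $T=0$ by Lemma \ref{L:triv}.

Finally, let $g_n=e$, and let $T$ be a limit point of $A_n^{-1}A_m$ as $m/n\to0$. We may assume $m\to\infty$, so $T$ is an endomorphism of $G_\bullet$. For fixed $k$, $A_n^{-1}D_{km}$ converges in distribution to $T(W_kW_k'^{-1})$, where the walks are driven by $\eta$. Step 1 and Lemma \ref{L:triv} again give $T=0$.
\end{proof}

We record three consequences of \eqref{doub}. First, $V_m\asymp V_n$ when $m\asymp n$. Second, if $g_n=e$, the family $\{A_n^{-1}S_k:k\le3n\}$ is tight. Third, with $\theta=\log2/\log L$,
\begin{equation}\label{conv}
|A_n^{-1}x|\le1\ \Longrightarrow\ x\in A_mB_2\ \mbox{ for some } m\le 1+2n|A_n^{-1}x|^\theta .
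\end{equation}
For $x\ne e$, take $m=\lceil n/2^i\rceil$, where $i$ is the largest integer with $L^i|A_n^{-1}x|\le1$.

\subsection{From weak to uniform convergence}

\begin{lem}\label{L:unif}
Let $(A_n)$ be a normalizing sequence, and let the probability measures $\eta_n$ converge weakly to $\eta$.
\begin{enumerate}
\item[\rm(i)] For $\kappa\in C_c(\R^d)$, the functions $\int\kappa(x\cdot_ny^{-1})\eta_n(dy)$ converge uniformly in $x$ to $\int\kappa(x\bullet y^{-1})\eta(dy)$, which belongs to $C_0(\R^d)$.
\item[\rm(ii)] Suppose that $\eta_n=q_n\,dx$ and that $\sup_x|q_n(z_n\cdot_nx)-q_n(x)|\to0$ whenever $z_n\to0$. Then $\eta$ has a density $p\in C_0(\R^d)$, and $q_n\to p$ uniformly and in $L^1$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Evaluate along a sequence of points $x_n$. If it converges, use weak convergence. If it tends to infinity, both integrals tend to $0$ by tightness.

(ii) Let $\kappa$ be a continuous probability density supported in $B_\eps$. The function in (i) equals $\int\kappa(z)q_n(z^{-1}\cdot_nx)dz$. The upper limit in $n$ of its uniform distance to $q_n$ tends to $0$ with $\eps$. So $(q_n)$ converges uniformly to a function in $C_0$, which must be the density of $\eta$. Scheff\'e's lemma gives convergence in $L^1$.
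\end{proof}

\subsection{Polynomial coordinates}\label{S:coord}

Suppose, as in \cite{C2}, that $G=(\R^d,\cdot)$ is given in polynomial coordinates, and that the laws $\cdot_t$ obtained by rescaling with $\delta_t$ converge to a group law $\bullet$. They are polynomials of bounded degree, so their derivatives converge too. Hence $(\delta_n)$, acting on the tangent space at $0$, is a normalizing sequence.

The exponential maps $\exp_t$ of the laws $\cdot_t$ converge to $\exp_\bullet$ locally uniformly, by continuous dependence for ordinary differential equations. All these maps are homeomorphisms of $\R^d$, so their inverses $\log_t$ converge locally uniformly as well. They preserve Lebesgue measure, and $\delta_{1/t}\circ\log=\log_t\circ\,\delta_{1/t}$. It follows that (A), weak convergence, and the local limit theorem with $p\in C_0$ hold in polynomial coordinates if and only if they hold in exponential coordinates. We continue to use the latter.

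\section{A pseudo-Poincar\'e inequality}\label{S:4}

\begin{defin}
A \emph{length} is a Borel function $\ell:G\to[0,\infty]$ such that $\ell(e)=0$, $\ell(x^{-1})=\ell(x)$ and $\ell(xy)\le\ell(x)+\ell(y)$. It is \emph{admissible} if $\E\ell(D_m)^2\le m$ for all $m\ge1$.
\end{defin}

\subsection{Lengths produced by the walk}

The next lemma replaces the spectral theorem, which is unavailable without symmetry. We use it in $L^2(G)$ and, when $\mu$ is discrete, in $\ell^2(G)$.

\begin{lem}\label{L:energy}
Let $f$ be square integrable, and set $u_k=\E\lambda(S_k)f$. For every $n\ge1$ there is $k\in[2n,3n]$ such that the length $\ell(x)=\|\lambda(x)u_k-u_k\|_2$ satisfies
$$
\E\ell(D_m)^2\le\frac{4m}{n}\|u_n\|_2^2\qquad\mbox{for all }m\ge1 .
$$
\end{lem}
\begin{proof}
The sequence $a_i=\|u_i\|_2^2$ is non-increasing, and we may assume $a_n>0$. Let $k$ maximize $a_i+ia_n/n$ over $n\le i\le3n$. Comparison with $i=3n$ gives $k\ge2n$. Comparison with $i=k-m$ gives $a_{k-m}-a_k\le ma_n/n$ for $m\le n$. Since $u_k=\E\lambda(S_m)u_{k-m}$,
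$$
\E\|\lambda(S_m^{-1})u_k-u_{k-m}\|_2^2=\E\|u_k-\lambda(S_m)u_{k-m}\|_2^2=a_{k-m}-a_k .
$$
Now $\ell(D_m)=\|\lambda(S_m'^{-1})u_k-\lambda(S_m^{-1})u_k\|_2$, so the claim for $m\le n$ follows from the triangle inequality. For $m>n$, use $\ell^2\le4a_n$.
\end{proof}

\subsection{Induction on scales}

\begin{pro}\label{P:PP}
Assume {\rm (CL)}. There are constants $R\ge2$ and $C$, and a compact set $K_0$, with the following property. For every admissible length $\ell$ and every $n\ge1$, each $x\in A_nB_R$ can be written
$$
x=yz,\qquad \ell(y)\le C\sqrt n,\qquad z\in K_0 .
$$
If {\rm (C)} holds and $x\in G^j$, then $y$ and $z$ can be taken in $G^j$.
\end{pro}

\begin{proof}
We argue for $j=1$ in general, and for every $j$ under (C). In either case the subspaces $A_m^{-1}G^j$ converge to $G_\bullet^j$. Indeed, take a basis of $G^j_\bullet$ made of $j$-fold brackets. The same brackets for $[\cdot,\cdot]_m$ are independent for large $m$, and they span $A_m^{-1}G^j$ by equality of dimensions.

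Let $\mathbb F^j$ be the $j$th term of the lower central series of the free group on $r$ letters. The $j$-fold group commutators of $x_1,\dots,x_r$ span $G_\bullet^j/G_\bullet^{j+1}$. By descending induction on $j$, there is therefore $R\ge2$ such that
$$
G_\bullet^j\subset\bigcup_{w\in\mathbb F^j}w(x_1,\dots,x_r)\bullet B_R\qquad\mbox{for all }j .
$$
The sets on the right are open, so a finite set $\mathcal W\subset\mathbb F^j$ of words suffices to cover $G^j_\bullet\cap\overline B_{LR}$. This covering is stable. There are $\rho>0$ and $m_0\ge2$ such that, whenever $m\ge m_0$ and $|x_i'-x_i|<\rho$ for all $i$,
\begin{equation}\label{cover}
(A_m^{-1}G^j)\cap\overline B_{LR}\subset\bigcup_{w\in\mathcal W}w(x_1',\dots,x_r')\cdot_mB_R ,
\end{equation}
where the words are evaluated with $\cdot_m$. Otherwise uncovered points would accumulate at an uncovered point of $G^j_\bullet\cap\overline B_{LR}$. Increase $m_0$ so that \eqref{gen} holds for $m\ge m_0$.

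Let $n\ge2m_0$ and $m=\lceil n/2\rceil$. By admissibility, $\P(\ell(D_m)^2>2m/c_\rho)\le c_\rho/2$. So \eqref{gen} provides $y_1,\dots,y_r\in G$ with
$$
\ell(y_i)^2\le2m/c_\rho,\qquad |A_m^{-1}y_i-x_i|<\rho .
$$
By \eqref{doub}, $A_nB_R\subset A_mB_{LR}$. By \eqref{cover}, each $x\in G^j\cap A_nB_R$ equals $w(y_1,\dots,y_r)\,x'$ for some $w\in\mathcal W$ and $x'\in A_mB_R$. The first factor lies in $G^j$ and has length at most $C\sqrt m$. Hence $x'\in G^j\cap A_mB_R$.

Repeat the argument with $x'$, until the index falls below $2m_0$. The lengths add up to at most $C\sqrt n$. The last remainder lies in $K_0=\bigcup_{m<2m_0}A_m\overline B_R$.
\end{proof}

This proof uses only \eqref{gen}, \eqref{doub} and the bounds $\E\ell(D_m)^2\le m$.

\section{Local limit theorem on lattices}\label{S:5}

\subsection{Regularity of the convolution powers}

Assume the hypotheses of Theorem \ref{T:LLT}, and write $\Gamma=\Gamma_\mu$. This discrete group contains a set that generates the Lie algebra of $G$. It is therefore cocompact, by the induction used in Proposition \ref{P:PP}. Fix a bounded fundamental domain $\Omega$ as in Theorem \ref{T:LLT}.

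\begin{pro}\label{P:reg}
There is $C$ such that, for all $n\ge1$, $\gamma\in G$ and $x\in\Gamma$,
\begin{equation}\label{reg}
\mu^{(n)}(\gamma)\le\frac C{V_n},\qquad
|\mu^{(n)}(x\gamma)-\mu^{(n)}(\gamma)|\le\frac C{V_n}\Big(\frac1n+|A_n^{-1}x|^\theta\Big)^{1/2}.
\end{equation}
\end{pro}

\begin{proof}
Let $\ell$ be an admissible length equal to $\infty$ off $\Gamma$. Each $\gamma\in\Gamma$ is a product of atoms of the variables $D_m$. So $\ell(\gamma)\le C_\gamma$, with $C_\gamma$ independent of $\ell$. If $x\in\Gamma$ in Proposition \ref{P:PP}, then $y\in\Gamma$, and $z$ lies in the finite set $\Gamma\cap K_0$. Hence
\begin{equation}\label{PP}
\ell(x)\le C\sqrt m\qquad\mbox{for }x\in F_m:=\Gamma\cap A_mB_R .
\end{equation}

Let $u_k=\mu^{(k)}\in\ell^2(G)$. Apply \eqref{PP} to a multiple of the length in Lemma \ref{L:energy}, restricted to $\Gamma$. Right convolution by $\mu$ is a contraction that commutes with $\lambda(x)$, so we may replace $k$ by $3n$. This gives
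\begin{equation}\label{L2}
\|\lambda(x)u_{3n}-u_{3n}\|_2\le C\sqrt{m/n}\,\|u_n\|_2,\qquad x\in F_m .
\end{equation}
Since $A_m^{-1}\Omega$ shrinks to $0$, the set $\Omega F_m$ contains $A_mB_1$ for large $m$. Thus $\#F_m\ge cV_m$ for all $m$. Let $\sigma$ be the uniform measure on $F_m$. Then $\|\sigma*u_{3n}\|_2\le\|\sigma\|_2\le CV_m^{-1/2}$. Averaging \eqref{L2} over $F_m$, we get
\begin{equation}\label{nash}
\|u_{3n}\|_2\le C\sqrt{m/n}\,\|u_n\|_2+CV_m^{-1/2}.
\end{equation}

Put $b_n=V_n^{1/2}\|u_n\|_2$ and $m=\lceil\eps n\rceil$. For $n\ge1/\eps$ we obtain $b_{3n}\le C\sqrt\eps\,b_n+C_\eps$, with $C$ independent of $\eps$. Choose $\eps$ with $C\sqrt\eps\le1/2$. Then $b_n$ is bounded along the powers of $3$. Since $\|u_n\|_2$ is non-increasing, $\|u_n\|_2\le CV_n^{-1/2}$ for all $n$.

For $N\ge6$, let $n=[N/6]$ and write $u_N=u_{3n}*u_{N-3n}$. The Cauchy--Schwarz inequality and \eqref{L2} give $\|u_N\|_\infty\le C/V_N$ and
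$$
\|\lambda(x)u_N-u_N\|_\infty\le C\sqrt{m/N}\,/V_N,\qquad x\in F_m .
$$
Together with \eqref{conv}, this proves \eqref{reg} when $|A_N^{-1}x|\le1$. In the remaining cases the second bound follows from the first.
\end{proof}

\subsection{Proof of Theorem \ref{T:LLT}}

Let $U$ be uniform on $\Omega$ and independent of the walk. Since $A_n^{-1}U\to0$, the variables $A_n^{-1}(US_ng_n^{-1})$ converge in distribution to $\eta$. Their densities $q_n$ are given by
$$
q_n\big(A_n^{-1}(\omega\gamma g_n^{-1})\big)=V_n\,\mu^{(n)}(\gamma)/c(\Gamma),\qquad \omega\in\Omega,\ \gamma\in\Gamma x_0^n .
$$
For $|z|\le1$ and $\omega\in\Omega$, write $(A_nz)\omega=\omega'x$ with $\omega'\in\Omega$ and $x\in\Gamma$. Then $|A_n^{-1}x|\le C|z|+o(1)$, uniformly in $z$ and $\omega$. By \eqref{reg},
$$
\sup_y|q_n(z\cdot_ny)-q_n(y)|\le C|z|^{\theta/2}+o(1),
$$
uniformly in $|z|\le1$. Lemma \ref{L:unif} shows that $q_n\to p\in C_0$, uniformly and in $L^1$. Taking $e\in\Omega$, uniform convergence gives \eqref{LLT}. Convergence in $L^1$ gives \eqref{TV} for any $\Omega$. The last display gives the H\"older estimate with $a=\theta/2$. \qed

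\subsection{Groups of polynomial volume growth}

By the theorems of Gromov and Malcev, an infinite finitely generated group $\Gamma$ of polynomial growth has a subgroup $\Gamma_0$ of finite index that is a lattice in some $G$. Fix a set $\mathcal T$ of left coset representatives. Write $\gamma=t(\gamma)\nu(\gamma)$ with $t(\gamma)\in\mathcal T$ and $\nu(\gamma)\in\Gamma_0$. Here we assume \eqref{doub}, which is automatic for dilations with positive exponents.

\begin{theo}\label{T:poly}
Let $\mu$ be a probability measure on $\Gamma$ with $\Gamma_\mu=\Gamma$. Let $(A_n)$ be a normalizing sequence satisfying \eqref{doub}. Suppose that $A_n^{-1}(\nu(S_n)g_n^{-1})$ converges in distribution to a full measure on $G_\bullet$. Then this measure has a density $p\in C_0(\R^d)$, and
$$
\sup_{\gamma\in\Gamma}\Big|\frac{[\Gamma:\Gamma_0]\,V_n}{c(\Gamma_0)}\,\mu^{(n)}(\gamma)-p\big(A_n^{-1}(\nu(\gamma)g_n^{-1})\big)\Big|\to0 .
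$$
\end{theo}
\begin{proof}
Let $\ell$ be an admissible length on $\Gamma$. As before, $\ell(\gamma)\le C_\gamma$ for each $\gamma$. The variables
$$
\widetilde D_m=\nu(S_m)\nu(S_m')^{-1}=t(S_m)^{-1}D_m\,t(S_m')
$$
therefore satisfy $\E\ell(\widetilde D_m)^2\le Cm$. They also satisfy \eqref{gen}. So Proposition \ref{P:PP} applies with $\widetilde D_m$ in place of $D_m$, and \eqref{PP} holds for $x\in(\Gamma_0\cap A_mB_R)\cup\mathcal T$.

The proof of Proposition \ref{P:reg}, carried out in $\ell^2(\Gamma)$, now gives \eqref{reg} for $x\in\Gamma_0$. It also gives $|\mu^{(n)}(t\gamma)-\mu^{(n)}(\gamma)|\le Cn^{-1/2}/V_n$ for $t\in\mathcal T$. Hence
$$
\P\big(\nu(S_n)=\nu(\gamma)\big)=[\Gamma:\Gamma_0]\,\mu^{(n)}(\gamma)+O(n^{-1/2}/V_n).
$$
The proof of Theorem \ref{T:LLT} now applies to the law of $\nu(S_n)$.
\end{proof}

\section{Weak convergence of the processes}\label{S:6}

\subsection{Triangular arrays}

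Let $k_n\to\infty$. For each $n$, let $\xi_{n,1},\xi_{n,2},\dots$ be independent copies of a random vector $\xi_n$. For smooth $\phi$ that is bounded together with its derivatives, put $\sA_n\phi=k_n\E[\phi(\xi_n)-\phi(0)]$. Let
$$
\psi_0(x)=\frac{|x|^2}{1+|x|^2},\qquad \psi_1(x)=\frac{x}{1+|x|^2},\qquad c_n=\sA_n\psi_0+|\sA_n\psi_1| .
$$
By Taylor's formula, $|\sA_n\phi|\le Cc_n\|\phi\|_{C^2}$.

We use two classical facts \cite[Chapter 15]{Ka}. First, the sums $\sum_{k\le k_n}\xi_{n,k}$ converge in distribution if and only if $\sA_n\phi\to\sA\phi$ for all such $\phi$, where $\sA$ is a L\'evy--Khintchine functional. It is then the functional of the limit law. Second, this happens along a subsequence whenever $c_n$ is bounded and
\begin{equation}\label{tail}
\lim_{M\to\infty}\limsup_{n\to\infty}k_n\P(|\xi_n|>M)=0 .
\end{equation}
Convergence of the sums implies both of these conditions.

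By Hunt's theorem, the formula $\sL f(x)=\sA\big(f(x\bullet\cdot)\big)$, $f\in C_c^\infty$, defines the generator of a unique L\'evy process $Z$ on $G_\bullet$, and $C_c^\infty$ is a core; see \cite{Hu} and \cite[Chapter 2]{HS}. The projection of $Z_1$ to $G_\bullet/G_\bullet^2$ has the same law as the projection of the limit of the sums, because the projection turns $\bullet$ into addition.

\begin{lem}\label{L:array}
If $\sum_{k\le k_n}\xi_{n,k}$ converges in distribution, then the processes $(\xi_{n,1}\cdot_n\dots\cdot_n\xi_{n,[k_nt]})_{t\ge0}$ converge weakly to $Z$.
\end{lem}
\begin{proof}
By the approximation theorem for Markov chains \cite[Theorem 19.28]{Ka}, it suffices to show that $\sL_nf(x):=\sA_n(f(x\cdot_n\cdot))$ converges uniformly to $\sL f$ for each $f\in C_c^\infty$. If $y_n\to y$, then $f(y_n\cdot_n\cdot)\to f(y\bullet\cdot)$ in the $C^2$ norm, so $\sL_nf(y_n)\to\sL f(y)$. If $y_n\to\infty$, then $\sL_nf(y_n)\to0$ by \eqref{tail}, and $\sL f(y_n)\to0$ too.
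\end{proof}

\subsection{Proof of Theorem \ref{T:DA}}

Take $\xi_{n,k}=A_n^{-1}X_k$ and $k_n=n$. Lemma \ref{L:array} shows that (b) implies (c), and (c) clearly implies (a). Assume (a), with limit $\eta$.

\emph{Step 1: tails.} Choose $M_0$ with $\P(|A_n^{-1}S_k|\ge M_0)\le1/2$ for all $k\le n$. Given $M$, choose $M'$ so that $|x|\ge M'$ and $|y|<M_0$ imply $|x\cdot_ny|\ge M$ for all $n$. Stopping the walk when it first leaves $A_nB_{M'}$ gives
$$
\P\Big(\max_{k\le n}|A_n^{-1}S_k|\ge M'\Big)\le2\,\P\big(|A_n^{-1}S_n|\ge M\big).
$$
So these maxima are tight, and hence so are the variables $\max_{k\le n}|\xi_{n,k}|$. This implies \eqref{tail}.

\emph{Step 2: $c_n$ is bounded.} Since $A_n^{-1}\to0$, we have $c_n=o(n)$. Suppose that $c_n\to\infty$ along a subsequence, and put $k_n'=[n/c_n]$. Then $k_n'\to\infty$ and $k_n'=o(n)$. The array with $k_n'$ terms in each row converges along a further subsequence, with a functional satisfying $\sA\psi_0+|\sA\psi_1|=1$. By Lemma \ref{L:array}, $A_n^{-1}S_{[k_n't]}$ converges to a non-constant L\'evy process. But Proposition \ref{P:scale} shows that $A_n^{-1}S_{[k_n't]}\to0$ in probability for each $t$, a contradiction.

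\emph{Step 3: uniqueness.} By Steps 1 and 2, every subsequence has a further subsequence along which (b) and (c) hold, with $Z_1$ of law $\eta$. It remains to show that the law of $Z_{1/k}$ does not depend on the subsequence, for each integer $k\ge1$. These laws determine $Z$, and so they determine $\sA$.

The law of $Z_{1/k}$ is $T\eta$, where $T$ is a limit point of $A_n^{-1}A_{[n/k]}$. By \eqref{doub}, $T$ is an automorphism of $G_\bullet$. It satisfies $\eta^{(k)}=T^{-1}\eta$. Let $\mathcal K$ be the group of automorphisms of $G_\bullet$ that preserve $\eta$. It is bounded by the argument of Step 2 in Proposition \ref{P:scale}, so it is a compact Lie group. Its elements preserve $\eta^{(k)}$, so $\mathcal K\subset T^{-1}\mathcal KT$. These two groups have the same dimension and the same number of components, and are therefore equal.

If $T'$ arises from another subsequence, then $T'^{-1}\eta=T^{-1}\eta$. Hence $T'\in\mathcal KT=T\mathcal K$, and $T'\eta=T\eta$. \qed

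\subsection{Proof of Corollary \ref{C:A}}

By Subsection \ref{S:coord} we may use exponential coordinates, in which $\mu$ is invariant under $x\mapsto-x$. Assume (A), and let $Q(x)=\max_i|x_i|^{\beta_i}$. Then $t\mu(t\le Q<2t)$ is bounded. Summing over dyadic scales gives $\mu(Q\ge t)\le C/t$. For $\xi_n=\delta_{1/n}X_1$ this yields
$$
n\P\big(Q(\xi_n)\ge M\big)\le C/M,\qquad n\E\big[|\xi_n|^2;\,Q(\xi_n)\le\eps\big]\le C\sum_{i}\eps^{2/\beta_i-1}.
$$
Since $\beta_i<2$, the vector sums converge to the symmetric infinitely divisible law with L\'evy measure $\mu_\bullet$ and no Gaussian part. Lemma \ref{L:array} gives the functional limit theorem.

The limit is full exactly when $\supp\mu_\bullet$ spans $G_\bullet/G_\bullet^2$. So (i) implies (ii). Conversely, (ii) implies (b) of Theorem \ref{T:DA}, and hence the vague convergence of $n\delta_{1/n}(\mu)$. Since $\delta_{t/[t]}\to I$, this is (A), and (i) follows. Finally, (ii) and (iii) are equivalent by Theorem \ref{T:LLT} and the comment after it. \qed

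\section{Non-lattice walks}\label{S:7}

In Subsections \ref{S:7.1}--\ref{S:7.3}, $\mu$ is non-lattice and satisfies (CL) and (C). Let $\pi_j:G^j\to G^j/G^{j+1}$ be the projection, and give the target the quotient norm. The map $\pi_j$ is a homomorphism, and it is invariant under conjugation by $G$. For $f\in C_c(G)$ and $h\in G$, put
$$
u_k^h=\E\lambda(S_kh)f .
$$
Let $k(n,h)\in[2n,3n]$ be the time given by Lemma \ref{L:energy} for the function $\lambda(h)f$.

\subsection{Upper bounds and densities of stable laws}\label{S:7.1}

\begin{lem}\label{L:net}
For each $\delta\in(0,1]$ there are a constant $C_\delta$ and a compact set $K_\delta$ with the following property. For every admissible length $\ell$, each $x\in G^j\cap A_mB_R$ can be written $x=ybw$, where
$$
y\in G^j,\quad \ell(y)\le C\sqrt m+C_\delta,\qquad b\in G^j\cap B_\delta,\qquad w\in G^{j+1}\cap K_\delta .
$$
The constant $C$ does not depend on $\delta$.
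\end{lem}
\begin{proof}
By Proposition \ref{P:PP}, it suffices to decompose $z\in G^j\cap K_0$ with $\ell(y)\le C_\delta$. The set $\supp D_1$ generates a dense subgroup of $G/G^2$. The image under $\pi_j$ of a $j$-fold commutator is multilinear in the projections of its entries. So products of $j$-fold commutators of words in $\supp D_1$ have dense image in $G^j/G^{j+1}$. Choose finitely many of them whose images are $\delta/2$-dense in $\pi_j(G^j\cap K_0)$.

Every neighborhood $O$ of a point of $\supp D_1$ contains a point with $\ell^2\le2/\P(D_1\in O)$. Substitute such points, from small fixed neighborhoods, for the finitely many letters involved. We obtain $y\in G^j$, lying in a fixed compact set, with $\ell(y)\le C_\delta$ and $|\pi_j(y^{-1}z)|<\delta$. Take $b\in G^j\cap B_\delta$ with $\pi_j(b)=\pi_j(y^{-1}z)$, and put $w=b^{-1}y^{-1}z$.
\end{proof}

\begin{pro}\label{P:upper}
\begin{enumerate}
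\item[\rm(i)] $\sup_h\|u_n^h\|_2\le C_fV_n^{-1/2}$ for all $n$.
\item[\rm(ii)] If $g_n=e$ and $\|A_n^{-1}\Ad(h_n)\|\to\infty$, then $V_n^{1/2}\|u^{h_n}_{k(n,h_n)}\|_2\to0$.
\end{enumerate}
\end{pro}

\begin{proof}
Fix $\delta\in(0,1]$ and an admissible length $\ell$. Let $m$ be large in terms of $\delta$. The elements $y$ given by Lemma \ref{L:net} then lie in $A_mB_{R+1}$, and their images are $\delta$-dense in $P_j:=\pi_j(G^j\cap A_mB_R)$. Choose among them a maximal set $F_j$ whose images are $\delta$-separated. Then $\#F_j\ge c\,\delta^{-\dim P_j}\,{\rm vol}(P_j)$. Write $A_m$ as the product of a map preserving the flag $(G^j)$ and an orthogonal map. This shows that $\prod_j{\rm vol}(P_j)$ is a constant multiple of $V_m$.

Let $F=F_1F_2\cdots F_s$. If the factors of $x,x'\in F$ first differ at level $j$, then $x^{-1}x'\in G^j$ and $|\pi_j(x^{-1}x')|\ge\delta$. So \emph{every conjugate} of $x^{-1}x'$ has norm at least $\delta$. Moreover,
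$$
\#F\ge c\,\delta^{-d}V_m,\qquad F^{-1}F\subset A_mB_C,\qquad \ell\le C\sqrt m+C_\delta\ \mbox{ on }F .
$$

Let $\sigma$ be the uniform measure on $F$. Fix $g\in G$ and $x\in F$. The functions $\lambda(xg)f$ and $\lambda(x'g)f$ are orthogonal unless $b=g^{-1}x^{-1}x'g$ lies in the compact set $(\supp f)(\supp f)^{-1}$. As $x'$ varies, the points $b$ in this set are $c\delta$-separated. They also satisfy $|A_m^{-1}\Ad(g)b|\le C$, so they lie in a slab of width $C/\|A_m^{-1}\Ad(g)\|$. Their number is thus at most $C\delta^{-d}\,\Theta(g)$, where
$$
\Theta(g)=\min\big\{1,\ \delta+\|A_m^{-1}\Ad(g)\|^{-1}\big\}.
$$
It follows that $\|\sigma*\lambda(g)f\|_2^2\le C\,\Theta(g)/V_m$.

Now take for $\ell$ a multiple of the length in Lemma \ref{L:energy}, with $k=k(n,h)$. Averaging over $F$ and using Minkowski's inequality, we get
\begin{equation}\label{nash2}
\|u_k^h\|_2\le\frac{C\sqrt m+C_\delta}{\sqrt n}\,\|u_n^h\|_2+CV_m^{-1/2}\,\E\big[\Theta(S_kh)^{1/2}\big],
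\end{equation}
where $C$ does not depend on $\delta$ or $h$. Take $\delta=1$ and use $\|u^h_{3n}\|_2\le\|u^h_k\|_2$. This is \eqref{nash}, and the same iteration gives (i).

For (ii), take $m=\lceil\eps n\rceil$. The variables $A_n^{-1}S_k$ are tight, so the maps $A_n^{-1}\Ad(S_k^{-1})A_n$ are bounded in probability. Since $\|A_n^{-1}A_m\|\le L$, we get $\|A_m^{-1}\Ad(S_kh_n)\|\to\infty$ in probability. By \eqref{nash2} and (i), the upper limit in (ii) is at most $C\sqrt\eps+C_\eps\sqrt\delta$. Let $\delta\to0$, and then $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:dens}]
The measure $\mu=\eta$ satisfies (CL) and (C) with $A_n=\tau_n$, so $\tau_n^{-1}\to0$. Consider the linear forms $\chi$ on $G/G^2$ with $|\int e^{i\chi}d\eta|=1$. They form a closed subgroup, which is invariant under $\chi\mapsto\chi\circ\tau_n^{-1}$. If it were non-trivial, it would not be discrete. It would then contain a line, contradicting fullness. So $\eta$ is non-lattice.

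Let $U$ be independent of the walk, with density $f\in C_c(G)$. The variables $\tau_n^{-1}(S_ng_n^{-1}U)$ converge in distribution to $\eta$. By Proposition \ref{P:upper}(i) with $h=g_n^{-1}$, their densities are bounded in $L^2$. So $\eta$ has a density in $L^2$, and $\eta^{(2)}$ has a density in $C_0$. The same then holds for $\eta$, which is the image of $\eta^{(2)}$ under a translation and an automorphism.
\end{proof}

From now on, $g_n=e$. The law $\check\mu$ of $X_1^{-1}$ then satisfies the same hypotheses as $\mu$. Let $\phi(x)=\langle f_0,\lambda(x)f\rangle$ with $f_0,f\in C_c(G)$. For $0\le k\le N$,
\begin{equation}\label{split}
\Phi_N(x):=\E\phi(x^{-1}S_Nh)=\big\langle\check\mu^{(N-k)}*\lambda(x)f_0,\ u_k^h\big\rangle .
\end{equation}
The indicator of any compact set $K$ is dominated by such a $\phi$. Taking $k=[N/2]$ and applying Proposition \ref{P:upper}(i) to $\mu$ and $\check\mu$, we obtain
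\begin{equation}\label{conc}
\sup_{g,h\in G}\P(gS_Nh\in K)\le C_K/V_N .
\end{equation}

\subsection{Equicontinuity}

\begin{pro}\label{P:equi}
For any sequence $(h_n)$ in $G$, put $u=u^{h_n}_{k(n,h_n)}$ and $\ell_n(x)=V_n^{1/2}\|\lambda(x)u-u\|_2$. Then
$$
\lim_{\eps\to0}\ \limsup_{n\to\infty}\ \sup_{x\in A_nB_\eps}\ell_n(x)=0 .
$$
\end{pro}

\begin{proof}
By passing to subsequences and using Proposition \ref{P:upper}(ii), we may assume that $\|A_n^{-1}\Ad(h_n)\|$ is bounded. Let
$$
\Lambda_j(\eps)=\limsup_{n\to\infty}\ \sup\{\ell_n(x):x\in G^j\cap A_nB_\eps\}.
$$
We show by descending induction on $j$ that $\Lambda_j(\eps)\to0$ as $\eps\to0$. This is trivial for $j=s+1$. Assume it for $j+1$.

By Lemma \ref{L:energy} and Proposition \ref{P:upper}(i), $c\sqrt n\,\ell_n$ is admissible. Decompose $x\in G^j\cap A_nB_\eps$ as $ybw$, using \eqref{conv} and Lemma \ref{L:net}. Since $A_n^{-1}K_\delta$ shrinks to $0$, the induction hypothesis shows that $\ell_n(w)\to0$ uniformly. Hence, for every $\delta$,
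$$
\Lambda_j(\eps)\le C\eps^{\theta/2}+\limsup_{n\to\infty}\ \sup_{b\in G^j\cap B_\delta}\ell_n(b).
$$
It remains to show that the last term tends to $0$ with $\delta$.

Fix $\eps'\in(0,1)$ and $M$. Let $\kappa$ be normalized Lebesgue measure on $G^{j+1}\cap A_nB_{\eps'}$; for $j=s$ this is the point mass at $e$. Conjugation by $b$ maps this set into $G^{j+1}\cap A_nB_{2\eps'}$ for large $n$. So, uniformly in $b$,
\begin{equation}\label{smooth}
\ell_n(b)\le V_n^{1/2}\|\kappa*(\lambda(b)u-u)\|_2+2\Lambda_{j+1}(2\eps')+o(1).
\end{equation}
Write $S=S_{k(n,h_n)}$ and $h=h_n$, and let $\mathcal G$ be the event $|A_n^{-1}S|\le M$. Split $u=u'+u''$, where $u'=\E[\lambda(Sh)f;\mathcal G]$. By \eqref{conc},
$$
V_n\|u''\|_2^2\le V_n\|u''\|_\infty\|u''\|_1\le C\,\P(\mathcal G^c),
$$
which tends to $0$ as $M\to\infty$, uniformly in $n$.

To treat $u'$, write $bSh=\zeta\,Sh\,b$, where $\zeta=b\cdot\Ad(Sh)(b^{-1})\in G^{j+1}$. On $\mathcal G$ we have $|A_n^{-1}\zeta|\le C_M\delta$, because $A_n^{-1}\Ad(h)$ is bounded. Let $\kappa_\zeta$ be the right translate of $\kappa$ by $\zeta$. Then
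$$
\kappa*(\lambda(b)u'-u')=\E\big[(\kappa_\zeta-\kappa)*\lambda(Shb)f;\mathcal G\big]+\kappa*\E\big[\lambda(Sh)(\lambda(b)f-f);\mathcal G\big].
$$
On $\mathcal G$, the measure $|\kappa_\zeta-\kappa|$ is dominated by a non-random measure $\kappa'$. It is Lebesgue measure, normalized as $\kappa$ is, on the shell
$$
\big\{w\in G^{j+1}:\ \big||A_n^{-1}w|-\eps'\big|\le C_M'\delta\big\}.
$$
For $j=s$ we take $\kappa'=0$. The mass of $\kappa'$ tends to $0$ with $\delta$, uniformly in $n$.

Choose a non-negative $f_1\in C_c(G)$ equal to $1$ on $\overline B_1\cdot\supp f$. Then
$$
|\kappa*(\lambda(b)u'-u')|\le\big(\|f\|_\infty\kappa'+\|\lambda(b)f-f\|_\infty\kappa\big)*\E\lambda(Sh)f_1 .
$$
By Proposition \ref{P:upper}(i), $V_n^{1/2}$ times the $L^2$ norm of the right side tends to $0$ with $\delta$, uniformly in $n$ and $b$. In \eqref{smooth}, now let $n\to\infty$, $\delta\to0$, $M\to\infty$ and $\eps'\to0$, in this order.
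\end{proof}

\subsection{Proof of Theorem \ref{T:NL}}\label{S:7.3}

Any function in $C_c(G)$ is a uniform limit of functions $\langle f_0,\lambda(\cdot)f\rangle$ supported in a fixed compact set. By \eqref{conc}, it suffices to treat $\phi$ of this form and to show that $p\in C_0$ exists. Fix a sequence $h=h_N$, and let $\Phi_N$ be as in \eqref{split}. Let $\kappa$ be a continuous probability density supported in $B_\eps$, and put $\kappa_N=V_N^{-1}\kappa\circ A_N^{-1}$.

We claim that
\begin{equation}\label{equi}
A_N^{-1}z_N\to0\ \Longrightarrow\ V_N\sup_x|\Phi_N(z_Nx)-\Phi_N(x)|\to0 .
\end{equation}
Take $n=[N/6]$ and $k=k(n,h)$ in \eqref{split}. Let $\Phi_N^\eps$ be obtained by replacing $u_k^h$ with $\kappa_N*u_k^h$. By the Cauchy--Schwarz inequality and Propositions \ref{P:upper}(i) and \ref{P:equi}, $\limsup_NV_N\|\Phi_N-\Phi_N^\eps\|_\infty$ tends to $0$ with $\eps$. Also, with $S=S_{N-k}$,
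$$
|\Phi_N^\eps(z_Nx)-\Phi_N^\eps(x)|\le\|f_0\|_1\|f\|_1\,\E\big\|\lambda(S^{-1}z_N^{-1}S)\kappa_N-\kappa_N\big\|_\infty .
$$
The right side is $o(1/V_N)$, because $A_N^{-1}(S^{-1}z_N^{-1}S)\to0$ in probability. This proves \eqref{equi}.

First take $h=e$, and $\phi\ge0$ with integral $1$. Then $V_N\Phi_N\circ A_N$ is the density of $A_N^{-1}(S_NU^{-1})$, where $U$ is independent of $S_N$ and has density $\phi$. By \eqref{equi} and Lemma \ref{L:unif}(ii), $\eta$ has a density $p\in C_0$.

For general $h$ and $\phi$, \eqref{equi} shows that $\limsup_NV_N\|\Phi_N-\kappa_N*\Phi_N\|_\infty$ tends to $0$ with $\eps$. Moreover,
$$
\kappa_N*\Phi_N(x)=\int\phi(x^{-1}yh)\,(\kappa_N*\mu^{(N)})(y)\,dy .
$$
By Lemma \ref{L:unif}(i), $V_N(\kappa_N*\mu^{(N)})\circ A_N$ converges uniformly to the convolution of $\kappa$ and $p$ on $G_\bullet$. That convolution tends to $p$ uniformly as $\eps\to0$. Since $x$ and the sequence $(h_N)$ are arbitrary, the theorem follows. \qed

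\subsection{A counterexample: proof of Theorem \ref{T:cex}}

We work on the group \eqref{heis}. Let $n_0=2$ and $n_{k+1}=n_k^{30}$. For an integer $a\neq0$, let $T(a)$ be the smallest $n_k$ with $|a|\le n_k$. Let $\mu$ be the average of the following four symmetric laws:
\begin{itemize}
\item the uniform law on $(\pm1,0,0)$ and $(\pm\sqrt2,0,0)$;
\item the law of $(0,Y,0)$, where $Y$ is symmetric $1/5$-stable;
\item the law with masses proportional to $n_k^{-1/4}$ at $(0,\pm n_k,0)$;
\item the law with masses proportional to $|a|^{-1-1/30}$ at $(a/T(a),0,a)$, for $a\in\Z\setminus\{0\}$.
\end{itemize}
This measure is non-lattice. Let $A_n={\rm diag}(n^{1/2},n^5,n^{30})$. Then $G_\bullet$ is the abelian group $\R^3$, and $V_n=n^{71/2}$.

The first coordinate of a step is bounded. The third law has tails $O(t^{-1/4})$, which are negligible at scale $n^5$. So the normalized vector sums converge to the product of a Gaussian law, a $1/5$-stable law and a $1/30$-stable law. By Theorem \ref{T:DA}, (CL) holds with this limit, which has a bounded continuous density.

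Let $n=n_k$ with $k$ large, $T=n_{k+1}=n^{30}$, and $h=(0,T,0)$. With probability at least $c>0$, each of the first $n$ steps has second coordinate at most $n^5$ and third coordinate at most $T$ in absolute value. On this event, $S_n=(x,y,z)$ satisfies
$$
|x|\le2n,\qquad |y|\le n^6,\qquad z=\sum a_i+O(n^7),
$$
where the $a_i$ are the third coordinates of the steps. Also,
$$
hS_nh^{-1}=(x,\,y,\,z-Tx).
$$
A step with $n<|a_i|\le T$ has first coordinate $a_i/T$, so it contributes nothing to $\sum a_i-Tx$. Every other step has $|a_i|\le n$ and first coordinate in $n^{-1}\Z\cup\{\pm\sqrt2\}$. Therefore
$$
z-Tx=-Tx'+O(n^7),\qquad x'\in\{i/n+j\sqrt2:\ |i|\le n^2,\ |j|\le n\}.
$$
So, with probability at least $c$, $hS_nh^{-1}$ lies in one of $O(n^3)$ central translates of a box of size $Cn\times Cn^6\times Cn^7$. By comparing volumes, each of these is covered by $O(n^{14})$ right translates of $\overline B_1$.

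By the Cauchy--Schwarz inequality, two independent copies of $hS_nh^{-1}$ lie in a common right translate of $\overline B_1$ with probability at least $cn^{-17}$. Let $K=\overline B_1\cdot\overline B_1^{\,-1}$. Since $\mu$ is symmetric, $D_n$ has the law of $S_{2n}$, so $\P(hS_{2n}h^{-1}\in K)\ge cn^{-17}$. Requiring the first and last steps to equal $h$ and $h^{-1}$, we obtain
$$
\P(S_{2n+2}\in K)\ge c\,T^{-1/2}n^{-17}=c\,n^{-32}.
$$
Hence $V_{2n+2}\,\P(S_{2n+2}\in K)\ge c\,n^{7/2}$, which tends to infinity along $n=n_k$. \qed

\end{document}
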